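\documentclass[11pt, oneside]{amsart}
\usepackage[a4paper, total={5.6in, 9in}]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\newtheorem{thmm}{Theorem}
\renewcommand{\thethmm}{\Alph{thmm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\ord}{ord}

\title[Transversality for marked points]{Transversality and similarity at the preperiodic
parameters of an arbitrary marked point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the intersections of an algebraic curve in the $(t,z)$-plane with the preperiodic
curves of the family $z^d+t$. Corvaja, Demeio, Masser and Zannier, and independently Ulmer and
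Urz\'ua, proved that a non-torsion section of an elliptic surface is tangent to torsion curves
at finitely many points only. We prove the dynamical counterpart for the unicritical family in
every degree. If $a$ is an algebraic function of $t$ which is not persistently preperiodic, then
the multiple zeros of all the functions $f_t^n(a)-f_t^m(a)$ lie in one finite set, unless $a$
belongs to the grand orbit of the critical point. In that case all but finitely many of them are
centers of hyperbolic components. The proof tests transversality at every place of a number
field. As a consequence, Tan Lei's similarity principle applies to every marked point, with
finitely many exceptional parameters.
\end{abstract}

\maketitle

\noindent{\small MSC-class 2020: 37F46, 37P45 (Primary); 37P20, 37P30 (Secondary).}

\section{Introduction}

Much of what is known about the small scales of the Mandelbrot set depends on the non-vanishing
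of a derivative. Douady and Hubbard \cite{DH} proved that the equation defining a Misiurewicz
parameter has a simple root there, and Tan Lei \cite{Tan} deduced that the Mandelbrot set and the
Julia set are asymptotically similar about that point. One proof of this transversality is
arithmetic. The derivative is an algebraic number, and its $2$-adic valuation shows that it
cannot be zero. The idea goes back to Gleason (see \cite{DH, Ep}). Siqueira \cite{Si} recently
used it for the correspondence $\langle z^2+c,-z^2+c\rangle$, where the dynamical proofs are not
available, and obtained a similarity theorem in that setting.

These results concern the orbit of the critical point. In this paper we keep the family
\[
f_t(z)=z^d+t, \qquad d\geq 2,
\]
and follow instead the orbit of an arbitrary algebraic function $a$ of the parameter.
Transversality may now fail. Our main result determines when it fails infinitely often.

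\subsection{Overview by examples.} Let $d=2$. For $a=(4-t)/3$ we have
\[
f_t(a)-a=(t+2)^2/9,
\]
so the graph of $a$ is tangent to a curve of repelling fixed points. For the constant $a=-1/2$ we
have $f_t^2(a)-a=(t+3/4)^2$, and the double root is a parabolic parameter. By interpolation, a
polynomial $a(t)$ can be given any finite number of tangencies. For $a=t$ there are infinitely
many, since $f_t^n(a)-a=f_t^n(0)^2$ has a double root at every center of period $n$. We shall see
that, up to the dynamics, this is the only example with infinitely many tangencies.

\subsection{Tangencies in arithmetic geometry.} Since the work of Baker and DeMarco \cite{BD},
preperiodic parameters of a marked point have been studied in parallel with torsion values of a
section of an elliptic surface. On the elliptic side, Corvaja, Demeio, Masser and Zannier
\cite{CDMZ} and Ulmer and Urz\'ua \cite{UU1, UU2} proved that all but finitely many torsion
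values of a non-torsion section are transversal. Related theorems hold in tori \cite{MM}, in
families of abelian varieties \cite{Ot} and in split semiabelian varieties \cite{BCO}. All of
them rely on a group law.

On the dynamical side, the available results produce some transversal parameters. Dujardin
\cite{Du} showed that they are dense in the bifurcation locus. Ghioca, Nguyen and Tucker
\cite{GNT} showed that $f_t^{n}(a)-f_t^m(a)$ has at least one new simple zero for all but
finitely many admissible pairs $(m,n)$. To our knowledge, the finiteness of the set of tangencies
has remained open for polynomial families, even for $z^2+t$ and an arbitrary constant $a$.

\subsection{Marked points in the unicritical family.}

\begin{defi}[\bf Marked point]
A \emph{marked point} consists of a smooth irreducible affine complex curve $X$ and two regular
functions $t,a$ on $X$, with $t$ non-constant, such that the functions
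\[
a_0=a, \qquad a_{n+1}=a_n^d+t
\]
are pairwise distinct.
\end{defi}

We write $c_n=f_t^n(0)$ for the critical orbit, and we call $a$ \emph{critically related} if
$a_k=c_l$ on $X$ for some $k,l\geq0$. A point $x\in X$ is a \emph{preperiodic parameter} if
$a(x)$ is preperiodic under $f_{t(x)}$. Its \emph{multiplier} is the multiplier of the cycle on
which $a(x)$ lands. The parameter is called repelling, parabolic or superattracting when this
cycle is.

\subsection{The transversality condition.}

\begin{defi}[\bf Tangency]
A point $x\in X$ is a \emph{tangency} if $\ord_x(a_n-a_m)\geq 2$ for some $n>m\geq0$. The set of
tangencies is denoted by $\Sigma(a)$. The \emph{transversality condition} holds at a preperiodic
parameter $x$ if $x\notin\Sigma(a)$.
\end{defi}

The main result reappears below as Theorem~\ref{main}.

\begin{thmm}[\bf Finiteness of tangencies]\label{A}
For every marked point, all but finitely many tangencies are superattracting. The set $\Sigma(a)$
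is infinite if and only if $a$ is critically related.
\end{thmm}

The next statement corresponds to the reducedness of elliptic divisibility sequences in
\cite{UU1}. Its general form is Corollary~\ref{count}.

\begin{thmm}[\bf Simple roots]
For every $a\in\C\setminus\{0\}$, the number of distinct $t\in\C$ with $f_t^n(a)=a$ is
$d^{n-1}-O(1)$ as $n\to\infty$.
\end{thmm}

\subsection{Asymptotic similarity between $M_a$ and $K_t$.} Let $K_t$ be the filled Julia set of
$f_t$. The set
\[
M_a=\{x\in X: a(x)\in K_{t(x)}\}
\]
is the Multibrot set $\M$ when $X=\C$ and $a=0$. Transversality is the only hypothesis missing
from Tan Lei's argument, so we obtain the following result (see Theorem~\ref{sim}).

\begin{thmm}[\bf Similarity for marked points]
With finitely many exceptions, the following holds at every repelling parameter $x$ for which
$K_{t(x)}$ has empty interior. The set $M_a$ is asymptotically self-similar about $x$, with the
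multiplier of $x$ as scale. Up to a nonzero factor, its limit model is that of $K_{t(x)}$ about
the cycle.
\end{thmm}

\noindent{\bf Remark.} We take from the valuation argument of \cite{Si} the principle that a
tangency is an algebraic condition, and may therefore be tested at any place, on the recursion
$\xi\mapsto 1+dz^{d-1}\xi$ satisfied by parameter derivatives. For the critical point one place
suffices, and the recursion contracts there. For an arbitrary marked point no place can be fixed
in advance. We let Kronecker's theorem choose a place at which the recursion expands, and we run
it backwards.

If the marked point has a preperiodic parameter in the shift locus of some place, then tangencies
cannot accumulate at that parameter, and equidistribution finishes the proof. The isolation step
is modelled on a lemma of Bedford, Lyubich and Smillie \cite[Lemma 6.4]{BLS}. Otherwise every
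preperiodic parameter lies over $\M$, and we count parameter rays, extending the proof of Douady
and Hubbard for Misiurewicz points. Parabolic parameters need a separate estimate. The
superattracting case of Theorem~\ref{A} is a consequence of a theorem of Favre and Gauthier
\cite{FG}. Our proof gives no effective bound in general, and we do not treat other families of
polynomials.

\section{Preliminaries}

The Green function $G_t(z)=\lim d^{-n}\log^+|f_t^n(z)|$ is continuous and plurisubharmonic on
$\C^2$, and pluriharmonic where it is positive. We have $K_t=\{G_t=0\}$ and
$\M=\{t:G_t(0)=0\}$. The B\"ottcher coordinate $\varphi_t(z)$ is holomorphic on
$\{(t,z):G_t(z)>G_t(0)\}$, is injective in $z$, and satisfies $\log|\varphi_t|=G_t$.

The set $\M$ is connected. Its Green function is $G_t(t)=d\,G_t(0)$, and its harmonic measure
$\mu_\M=\frac1{2\pi}\Delta G_t(t)$ is the distribution of the landing points of the parameter
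rays. If $t\notin\M$, then $0\notin K_t$ and all cycles of $f_t$ are repelling.

\subsection{Rays, wakes and parabolic cycles.} The following three theorems are classical.

\begin{thm}[\bf Stability of rays]\label{rays}
Let $t_0\in\M$, and let $z_0$ be a preperiodic point of $f_{t_0}$ whose orbit avoids $0$ and
lands on a repelling cycle. Let $\gamma(t)$ be its holomorphic continuation. Then a ray of
rational angle $\theta$ lands at $z_0$. Moreover, there are a neighborhood $\Delta$ of $t_0$ and
a continuous map $\psi:\Delta\times[0,\infty)\to\C$, holomorphic in $t$, such that
$\psi(t,0)=\gamma(t)$ and, for $\ell>0$, $\psi(t,\ell)$ is the point of potential $\ell$ on the
ray of angle $\theta$ of $f_t$.
\end{thm}

\begin{proof}[References]
See \cite[\S18]{Mi1} for the landing, and \cite[Expos\'e VIII]{DH} or \cite[Appendix B]{GM} for
the stability.
\end{proof}

\begin{thm}[\bf Wakes and the Yoccoz inequality]\label{wakes}
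Suppose that $f_{t_*}$ has a cycle of period $n$ with multiplier $e^{2\pi i r/N}$, where
$N\geq2$ and $\gcd(r,N)=1$.
\begin{enumerate}[label=(\roman*)]
\item Two parameter rays, with distinct angles of period $nN$ under multiplication by $d$, land
at $t_*$. They bound an open set $W$, the wake, on which the cycle has a repelling holomorphic
continuation with combinatorial rotation number $r/N$. This continuation is continuous at $t_*$.
\item For $t\in W\cap\M$, some logarithm of the multiplier of this cycle lies within
$2n(\log d)/N$ of $2\pi i r/N$.
\end{enumerate}
\end{thm}

\begin{proof}[References]
For (i), see \cite{Mi2} when $d=2$ and \cite{EMS} in general. Part (ii) is the
Pommerenke--Levin--Yoccoz inequality \cite{Hu}, applied to $f_t^n$.
\end{proof}

\begin{thm}[\bf Parabolic cycles]\label{GO}
Let $z_0$ have exact period $n$ under $f_{t_0}$, with multiplier $\lambda$. If $\lambda=1$, then
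$\partial_tf_t^{jn}(z_0)\neq0$ at $t=t_0$ for every $j\geq1$. If $\lambda$ is a root of unity
other than $1$, then the multiplier $\lambda(t)$ of the continuation of the cycle satisfies
$\lambda'(t_0)\ne0$.
\end{thm}

\begin{proof}[References]
This is due to Douady and Hubbard for $d=2$. For every $d$, see \cite[\S2]{GO}.
\end{proof}

\subsection{Marked points over number fields.} Suppose that $(X,t,a)$ is defined over a number
field $\K$. Each place $v$ of $\K$ gives a complete algebraically closed field $\C_v$ and an
analytic curve $X_v^{\rm an}$, in the sense of Berkovich when $v$ is finite. The function
$g_v=\lim d^{-n}\log^+|a_n|_v$ is continuous and subharmonic on $X_v^{\rm an}$. Its Laplacian has
finite positive mass, and we normalize it to a probability measure $\mu_v$.

\begin{thm}[\bf Equidistribution]\label{equi}
For every sequence of distinct preperiodic parameters and every place $v$, the
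$\operatorname{Gal}(\overline\Q/\K)$-orbits equidistribute to $\mu_v$. In particular, an infinite
Galois-stable set of preperiodic parameters meets every open subset of $X_v^{\rm an}$ of positive
$\mu_v$-measure.
\end{thm}

\begin{proof}[References]
See \cite{FG}, where this is deduced from the theorems of Thuillier and Yuan, or
\cite[Theorem 6.2.3]{YZ}.
\end{proof}

\begin{thm}[\bf Favre and Gauthier]\label{FG}
If $(X,t,a)$ is defined over a number field, and both $a(x)$ and $0$ are preperiodic under
$f_{t(x)}$ for infinitely many $x$, then $a$ is critically related.
\end{thm}

\begin{proof}[References]
By \cite[Theorem D]{FG}, for a primitive non-integrable family the hypothesis gives
$a_k=\sigma(c_l)$, where $\sigma$ is an affine symmetry of the Julia set. For $t\ne0$ these
symmetries are the maps $z\mapsto\zeta z$ with $\zeta^d=1$, so $a_{k+1}=c_{l+1}$. The family is
non-integrable, because $f_t$ is conjugate to a monomial or, up to sign, to a Chebyshev
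polynomial for finitely many $t$ only. It is primitive, which means that $f_t\neq\sigma\circ P^n$
for $n\geq2$. Indeed, such an equality would force $0$ to be the only critical point of $P$ and
to be fixed by $P$, so that $t=0$.
\end{proof}

\subsection{Similarity.} For a closed set $B\subset\C$ and $r>0$, put
$B_r=(B\cap\overline{\mathbb D}_r)\cup\partial\mathbb D_r$. Following \cite{Tan}, a closed set
$Y$ is \emph{asymptotically $\lambda$-self-similar about $0$ with limit model $B$} if
$(\lambda^jY)_r\to B_r$ in the Hausdorff metric for some $r>0$. For subsets of $X$ we use a local
coordinate.

\section{Transversality}

The polynomial $f_t^n(z)-f_t^m(z)$ divides $f_t^{n'}(z)-f_t^{m'}(z)$ whenever $m'\geq m$ and
$n-m$ divides $n'-m'$. It follows that
\begin{equation}\label{iter}
\Sigma(a_k)=\Sigma(a)\qquad(k\geq0).
\end{equation}
The first lemma holds over $\C$ and over every $\C_v$, with the same proof.

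\begin{lem}[\bf Repelling parameters]\label{rep}
Let $x$ be a repelling parameter. Suppose that $a_m(x)$ is periodic, and let $p(t)$ be the
analytic continuation of this periodic point.
\begin{enumerate}[label=(\roman*)]
\item $x\in\Sigma(a)$ if and only if $\ord_x(a_m-p\circ t)\geq2$.
\item The functions $a_j$ are not uniformly bounded on any neighborhood of $x$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $n$ be the period and $\lambda$ the multiplier. The order $e$ of $a_m-p\circ t$ at $x$ is
finite, since $a_{m+n}\neq a_m$. The cycle avoids $0$, so $a_{m+i}-f_t^i(p)$ also has order $e$
for every $i\geq0$. For $j\geq1$,
\[
a_{m+i+jn}-a_{m+i}=\bigl(a_{m+i}-f_t^i(p)\bigr)\bigl(\lambda^j-1+o(1)\bigr)
\]
has order $e$ as well. Every difference of two iterates that vanishes at $x$ divides one of
these, which proves (i).

The leading Taylor coefficient of $a_{m+jn}-p\circ t$ at $x$ is $\lambda^j$ times that of
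$a_m-p\circ t$. Hence (ii) follows from the Cauchy estimates.
\end{proof}

\begin{lem}[\bf Motion of the preperiodic points]\label{motion}
If $t\notin\M$, all roots of $f_t^n(z)-f_t^m(z)$ are simple. Over a disk
$\Delta\subset\C\setminus\M$, every preperiodic point extends to a holomorphic function on
$\Delta$ with preperiodic values, and two different such functions have disjoint graphs.
\end{lem}

\begin{proof}
At a root $z$, the derivative equals $(f_t^m)'(z)(\lambda^j-1)$, where $\lambda$ is the
multiplier of the cycle and $j\geq1$. It is nonzero, because the orbit avoids $0$ and
$|\lambda|>1$. The polynomial is monic in $z$, so its roots form an unbranched covering of
$\Delta$. Any two preperiodic points are roots of a common polynomial of this form.
\end{proof}

\begin{thm}[\bf Finiteness of tangencies]\label{main}
Let $(X,t,a)$ be a marked point.
\begin{enumerate}[label=(\roman*)]
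\item Only finitely many points of $\Sigma(a)$ are not superattracting.
\item $\Sigma(a)$ is infinite if and only if $a$ is critically related.
\end{enumerate}
\end{thm}

The proof occupies Sections~\ref{confined} and~\ref{proof}. We first draw the consequences.

\begin{cor}[\bf Simple roots]\label{count}
If $a$ is not critically related, then
\[
\sum_{x\in X}\max\{\ord_x(a_n-a)-1,\,0\}
\]
is bounded independently of $n\geq1$.
\end{cor}

\begin{proof}
Since $\Sigma(a)$ is finite, it suffices to bound $\ord_x(a_n-a)$ at a fixed point $x$ of $X$ at
which $a(x)$ is periodic. Let $k$ be a period of $a(x)$ and put $\lambda=(f_{t(x)}^k)'(a(x))$.
The quotient $(a_{(i+1)k}-a_{ik})/(a_k-a)$ is regular and takes the value $\lambda^i$ at $x$.
Hence $a_{jk}-a$ and $a_k-a$ have the same order at $x$, unless
$1+\lambda+\dots+\lambda^{j-1}=0$.

Apply this with $k$ the exact period. In the exceptional case, $\lambda$ is a root of unity of
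some order $q\geq2$ dividing $j$, and we apply it again with $qk$ in place of $k$. Thus
$\ord_x(a_n-a)$ takes at most two nonzero values.
\end{proof}

A constant $a\neq0$ is not critically related, since $a_k(0)\neq0=c_l(0)$ at $t=0$. As
$f_t^n(a)-a$ has degree $d^{n-1}$ in $t$, Theorem B follows.

\section{Self-similarity for the set $M_a$}

Let $x$ be a repelling parameter, and let $m$, $n$, $p(t)$ and $\lambda$ be as in
Lemma~\ref{rep} and its proof. Let $\lambda(t)$ be the multiplier of $p(t)$. The Poincar\'e
function $\Psi_t$ is the entire function determined by
\[
\Psi_t(0)=p(t),\qquad\Psi_t'(0)=1,\qquad f_t^n(\Psi_t(w))=\Psi_t(\lambda(t)w).
\]
It depends holomorphically on $t$. Put $\Psi=\Psi_{t(x)}$. The set $\Psi^{-1}(K_{t(x)})$ is the
limit model of $K_{t(x)}$ about $a_m(x)$.

\begin{thm}[\bf Similarity for marked points]\label{sim}
For all but finitely many repelling parameters $x$, the derivative $\kappa$ of $a_m-p\circ t$ at
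$x$, in a local coordinate $s$ centered at $x$, is nonzero. If in addition $K_{t(x)}$ has empty
interior, then $M_a$ is asymptotically $\lambda$-self-similar about $x$ with limit model
$B=\kappa^{-1}\Psi^{-1}(K_{t(x)})$.
\end{thm}

\begin{proof}
The first assertion follows from Theorem~\ref{main} and Lemma~\ref{rep}. The rest is Tan Lei's
argument. Write $a_m=\Psi_t(u(s))$ with $u(s)=\kappa s+O(s^2)$. Then
$a_{m+jn}=\Psi_t(\lambda(t)^ju(s))$. Since $(1+O(|\lambda|^{-j}))^j\to1$, the functions
$F_j(s)=a_{m+jn}(s/\lambda^j)$ converge locally uniformly to $\Psi(\kappa s)$.

Now $s\in\lambda^jM_a$ if and only if $F_j(s)\in K_{t(s/\lambda^j)}$. The set
$\{(t,z):z\in K_t\}$ is closed, so every limit of points of $\lambda^jM_a$ lies in $B$.
Conversely, suppose that $\Psi(\kappa s_0)$ is a repelling periodic point, with continuation
$q(t)$. By Hurwitz's theorem, the equations $F_j(s)=q(t(s/\lambda^j))$ have solutions tending to
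$s_0$, and these solutions lie in $\lambda^jM_a$. Such points $s_0$ are dense in $B$, because
$\Psi$ is open and repelling periodic points are dense in $K_{t(x)}$.
\end{proof}

\section{Marked points confined to the Multibrot set}\label{confined}

Let $\overline X$ be the smooth compactification of $X$, and let $\mathfrak g$ be its genus. The
points of $\overline X\setminus X$ are called punctures.

\begin{defi}[\bf Confined marked point]
A marked point is \emph{confined} if $t$ or $a$ has a pole at each puncture, and $t(x)\in\M$ for
every preperiodic parameter $x$.
\end{defi}

\begin{thm}[\bf Transversality for confined marked points]\label{conf}
Let $a$ be confined.
\begin{enumerate}[label=(\roman*)]
\item Only finitely many tangencies are repelling.
\item If $x$ is a parabolic parameter and $dt(x)\neq0$, then the multiplier of $x$ is $1$ and
$x\notin\Sigma(a)$.
\end{enumerate}
\end{thm}

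No arithmetic is used in this section. We assume throughout that $a$ is confined, and we write
\[
g(x)=G_{t(x)}(a(x)),\qquad h(x)=G_{t(x)}(0),\qquad E=\{x\in X:g(x)>0\}.
\]
Both functions are continuous and subharmonic, and $g$ is harmonic on $E$.

\subsection{The B\"ottcher map of the marked point.}

\begin{lem}\label{dich}
The set $\{h>0\}$ has finitely many components. On each of them, either $g>0$ everywhere or
$g\equiv0$. In particular, $h=0$ on the boundary of $E$ in $X$.
\end{lem}

\begin{proof}
The first claim holds because $\widehat\C\setminus\M$ is connected and
$t:\overline X\to\widehat\C$ has finite degree. Near a point of $\{h>0\}$, choose three
preperiodic functions as in Lemma~\ref{motion}. The functions $a_j$ avoid their graphs, since $a$
is confined. By Montel's theorem, $(a_j)$ is a normal family there. It is not normal at a
boundary point of $E$, where it is bounded although it tends to $\infty$ at nearby points. So
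$\partial E$ does not meet $\{h>0\}$.
\end{proof}

\begin{lem}\label{punct}
Let $s$ be a local coordinate at a puncture $y$. Near $y$, either $g=\alpha\log(1/|s|)+O(1)$ with
$\alpha>0$, or $g\equiv0$.
\end{lem}

\begin{proof}
Let $e\geq0$ be the order of the pole of $t$ at $y$. Suppose that some $a_k$ has a pole of order
greater than $e/d$. Then $|a_k|\geq4$ and $|a_k|^d\geq2|t|$ near $y$. Hence
$d^kg=\log|a_k|+O(1)$, and we are in the first case.

Otherwise $e>0$, and every $a_k$ has a pole of order exactly $e/d$, since a smaller order would
give $a_{k+1}$ a pole of order $e$. Choose a meromorphic germ $\tau$ with $\tau^d=-t$, and put
$\eta=\tau^{1-d}$ and $w_k=a_k/\tau$. These germs are holomorphic, $\eta(y)=0$, and
$w_k^d=1+\eta w_{k+1}$. Thus
\begin{equation}\label{rec}
w_k=\zeta_k(1+\eta w_{k+1})^{1/d},\qquad\zeta_k^d=1.
\end{equation}
Fix a disk about $y$ on which $|\eta|\leq1/4$. The maps $W\mapsto\zeta_k(1+\eta W)^{1/d}$ are
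uniform contractions of the set of holomorphic functions on this disk that are bounded by $2$.
So \eqref{rec} has a solution $(W_k)$ in this set. Since
$\ord_y(w_k-W_k)\geq1+\ord_y(w_{k+1}-W_{k+1})$ for every $k$, we get $w_k=W_k$. Therefore
$|a_k|\leq2|\tau|$ on the disk for every $k$, and $g\equiv0$ there.
\end{proof}

Let $\widehat E$ be the union of $E$ and the punctures of the first kind. It is open in
$\overline X$, and its boundary lies in $X$.

\begin{lem}\label{dom}
There is $C>0$ such that $h\leq Cg$ on $E$.
\end{lem}

\begin{proof}
We have $h=O(\log(1/|s|))$ at each puncture. So, for large $C$, the function $h-Cg$ is negative
near the punctures that belong to $\widehat E$. It is subharmonic on $E$, and it vanishes on
$\partial\widehat E$ by Lemma~\ref{dich}. The maximum principle applies.
\end{proof}

Replacing $a$ by $a_k$ multiplies $g$ by $d^k$ and, by \eqref{iter}, does not change $\Sigma(a)$.
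We may therefore assume from now on that
\begin{equation}\label{hg}
h<g\quad\text{on }E.
\end{equation}
Then $A(x)=\varphi_{t(x)}(a(x))$ is holomorphic on $E$, and $\log|A|=g$. It extends to a proper
holomorphic map
\[
A:\widehat E\longrightarrow\widehat\C\setminus\overline{\mathbb D}
\]
of some finite degree $D$. (If $E$ were empty, there would be no repelling parameter, by
Lemma~\ref{rep}.)

If $R>1$ is a regular value of $|A|$, the compact surface $\{|A|\geq R\}$ has at most $D$
boundary circles and total genus at most $\mathfrak g$. By the Riemann--Hurwitz formula, it
contains at most $2D+2\mathfrak g$ critical points of $A$. This bound does not depend on $R$, so
there is $R_0>1$ such that $A$ is a covering over $\{1<|w|<R_0\}$. An \emph{$A$-ray of angle
$\theta$} is a lift of the segment $\{e^{\ell+2\pi i\theta}:0<\ell<\log R_0\}$. It \emph{lands}
at $x$ if it converges to $x$ as $\ell\to0$.

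\subsection{Repelling parameters.}

\begin{lem}\label{two}
Let $x\in\Sigma(a)$ be repelling, and suppose that the orbit of $a(x)$ avoids $0$. Then two
different $A$-rays with the same rational angle land at $x$.
\end{lem}

\begin{proof}
Since $t(x)\in\M$, Theorem~\ref{rays} applies to $z_0=a(x)$ and provides $\theta$, $\gamma$ and
$\psi$. The orbit avoids $0$, so Lemma~\ref{rep} shows that $a-\gamma\circ t$ vanishes at $x$ to
some order $e\geq2$. By Rouch\'e's theorem, for small $\ell>0$ the equation
\begin{equation}\label{onray}
a(y)=\psi(t(y),\ell)
\end{equation}
has $e$ solutions $y$ in a fixed small disk about $x$, counted with multiplicity. They tend to
$x$ as $\ell\to0$.

At a solution we have $g(y)=\ell>0$, so $h(y)<\ell$ by \eqref{hg}. Near $y$ we may thus apply
$\varphi_t$ to both sides, and \eqref{onray} becomes $A=e^{\ell+2\pi i\theta}$ with the same
multiplicity. For $\ell<\log R_0$ this equation has simple solutions only. Hence the $e$
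solutions are distinct and depend continuously on $\ell$. They trace the ends of $e$ different
$A$-rays of angle $\theta$.
\end{proof}

\begin{lem}\label{genus}
At most $(\mathfrak g+1)D(D-1)$ points are landing points of two different $A$-rays with the same
rational angle.
\end{lem}

\begin{proof}
Slit the annulus $\{1<|w|<R_0\}$ along a radius of irrational angle, and call the resulting disk
$Q$. Its preimage consists of $D$ disjoint disks $Q_1,\dots,Q_D$, each mapped conformally onto
$Q$. Two different $A$-rays with the same rational angle lie in different disks. Fix $i\neq j$.
Suppose that $x_1,\dots,x_k$ are distinct points, and that the rays of angle $\theta_\nu$ in
$Q_i$ and in $Q_j$ both land at $x_\nu$. The angles $\theta_\nu$ are then distinct. It suffices
to show that $k\leq2\mathfrak g+2$.

Draw in $Q$ a star with $k$ arms, disjoint except at the center, such that the $\nu$th arm ends
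along the radius of angle $\theta_\nu$. Lift the star to $Q_i$ and to $Q_j$, and add the points
$x_\nu$. We obtain a graph embedded in $\overline X$, with two vertices joined by $k$ edges.
Since $A$ preserves orientation, the edges have the same cyclic order at the two vertices.

A boundary curve of a regular neighborhood of this graph therefore follows the edges
$\nu,\nu+1,\nu+2,\dots$, in alternating directions. So there is one boundary curve if $k$ is odd,
and there are two if $k$ is even. The neighborhood has Euler characteristic $2-k$, and hence
genus at least $(k-2)/2$. This genus is at most $\mathfrak g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conf}(i)]
Lemmas~\ref{two} and~\ref{genus} deal with the repelling tangencies whose orbit avoids $0$. Apply
Lemma~\ref{two} also to the critical value, that is, to $X=\C$ and $a=t$, where $D=1$. This
recovers the theorem of Douady and Hubbard: if the critical orbit of $f_{t_0}$ lands on a
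repelling point $c_i(t_0)=p(t_0)$, then $c_i-p$ has a simple zero at $t_0$.

Now let $x$ be a repelling parameter with $a_j(x)=0$ and $dt(x)\neq0$. In a local coordinate $s$
at $x$ we have $a_{j+1}=t+a_j^d=c_1+O(s^2)$. Thus $a_{j+i}=c_i+O(s^2)$ for all $i\geq1$. It
follows that $a_{j+i}-p\circ t$ has a simple zero at $x$ for large $i$, with $p$ the appropriate
periodic point, and $x\notin\Sigma(a)$. Finally, $dt$ has finitely many zeros.
\end{proof}

\subsection{Parabolic parameters.} Suppose that $f_{t_0}$ has a point of exact period $n$ whose
multiplier is a root of unity of order $q\geq2$. Let $p(t)$ be its continuation and $\lambda(t)$
the multiplier of $p(t)$. For suitable parameters at distance $\varepsilon$ from $t_0$, the
critical point escapes in time $O(1/\varepsilon)$, whereas points close to $p(t)$ need much
longer. The next two lemmas make this precise.

\begin{lem}\label{fast}
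There are $C>0$ and parameters $t_j\to t_0$, $t_j\neq t_0$, such that
$G_{t_j}(0)\geq\exp(-C/|t_j-t_0|)$.
\end{lem}

\begin{proof}
By Theorem~\ref{GO}, there is a closed disk $\Delta$ centered at $t_0$ on which $p$ is defined,
$\lambda\neq1$, and $\lambda$ is bi-Lipschitz. For each large prime $N$ we can thus find $t_*$
with $|t_*-t_0|=O(1/N)$ and $\lambda(t_*)=e^{2\pi ir/N}$, where $0<r<N$. Let $W$ be the wake of
$t_*$, and put $L=(W\cap\M)\cup\{t_*\}$. This set is compact and connected, because $\M$ is
connected and meets $\partial W$ only at $t_*$.

Let $L'$ be the component of $L\cap\Delta$ that contains $t_*$. Since $p(t)$ is a simple root of
$f_t^n(z)-z$ for $t\in\Delta$, the continuation in Theorem~\ref{wakes} agrees on $L'$ with the
cycle of $p(t)$. By part (ii) of that theorem, $|\lambda(t)-\lambda(t_0)|=O(1/N)$ on $L'$. Hence
$L'$ lies in the disk $|t-t_0|\leq C_0/N$, with $C_0$ independent of $N$. For large $N$ the set
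$L'$ does not reach $\partial\Delta$, so $L'=L$.

The two angles bounding $W$ are distinct multiples of $1/(d^{nN}-1)$. Therefore
$\mu_\M(L)\geq d^{-nN}$. By Jensen's formula, the mean of $G_t(t)$ over the circle
$|t-t_0|=2C_0/N$ is at least $d^{-nN}\log2$. We choose a point of this circle at which $G_t(t)$
is largest.
\end{proof}

\begin{lem}\label{slow}
For every $C_1>0$ there is $c>0$ with the following property. If $\varepsilon$ is small,
$|t-t_0|\leq\varepsilon$ and $|z-p(t)|\leq C_1\varepsilon$, then
\[
G_t(z)\leq\exp\bigl(-c\,\varepsilon^{-1}\log(1/\varepsilon)\bigr).
\]
\end{lem}

\begin{proof}
Put $F_t(\zeta)=f_t^{nq}(p(t)+\zeta)-p(t)$. The quadratic coefficient of $F_{t_0}$ is a multiple
of $1+\lambda(t_0)+\dots+\lambda(t_0)^{q-1}=0$. Since $F_t(0)=0$, it follows that
\[
F_t(\zeta)=\zeta\bigl(1+O(|t-t_0|)+O(|\zeta|^2)\bigr).
\]
So $|F_t(\zeta)|\leq e^{C_2\varepsilon}|\zeta|$ as long as $|\zeta|\leq\varepsilon^{1/2}$. An
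orbit that starts with $|\zeta|\leq C_1\varepsilon$ stays in this range for
\[
J=\bigl\lfloor(C_2\varepsilon)^{-1}\log(\varepsilon^{-1/2}/C_1)\bigr\rfloor
\]
steps. Hence $G_t(z)=O(d^{-nqJ})$.
\end{proof}

We also need the usual coding of a Cantor Julia set. For $t\notin\M$ and $k\geq-1$, put
$U_t^k=\{G_t<d^{-k}G_t(0)\}$. The set $U_t^{-1}$ is a disk that does not contain the critical
value. Its preimage $U_t^0$ is relatively compact in it and has $d$ components, which are
permuted simply transitively by the $d$th roots of unity. Two points $z,w\in K_t$ lie in the same
component of $U_t^k$ if and only if $f_t^i(z)$ and $f_t^i(w)$ lie in the same component of
$U_t^0$ for $0\leq i\leq k$. If $z\neq w$, there is a largest such $k$, which we denote by
$\nu_t(z,w)$.

The function $\nu_t(z,w)$ is locally constant in $(t,z,w)$. Indeed, for $z,w\in K_t$ there is
exactly one $d$th root of unity $\zeta$ such that $z$ and $\zeta w$ can be joined by a path in
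$U_t^0$. Such a path survives small perturbations, so $\zeta$ is locally constant.

\begin{proof}[Proof of Theorem~\ref{conf}(ii)]
We use $t$ as a coordinate near $x$, and put $t_0=t(x)$. Let $n$ be the exact period of the cycle
and $\lambda$ its multiplier.

Suppose that $\lambda=1$. If $x$ were a tangency, then $a_{m+jn}-a_m$ would have a multiple zero
at $x$ for some $j\geq1$ and some $m$ with $a_m(x)$ periodic. Since $\lambda^j-1=0$, its
derivative at $x$ is the partial derivative $\partial_tf_t^{jn}$ at $(t_0,a_m(x))$. This is
nonzero by Theorem~\ref{GO}.

Suppose that $\lambda\neq1$, and let $a_m(x)=p(t_0)$. For some $C_1$, both $a_m$ and $a_{m+n}$
lie within $C_1|t-t_0|$ of $p(t)$ near $x$. Let $x_j$ be the point near $x$ over the parameter
$t_j$ of Lemma~\ref{fast}. By Lemmas~\ref{fast} and~\ref{slow}, there are integers $k_j\to\infty$
such that
\begin{equation}\label{deep}
\{z:|z-p(t_j)|\leq C_1|t_j-t_0|\}\subset U_{t_j}^{k_j}.
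\end{equation}
In particular $g(x_j)<h(x_j)$ for large $j$. By \eqref{hg}, this forces $g(x_j)=0$.

By Lemma~\ref{dich}, infinitely many $x_j$ lie in one component $V$ of $\{h>0\}$, and $g\equiv0$
on $V$. At every point of $V$, the values of $a_m$ and $a_{m+n}$ thus belong to $K_t$. They are
different, because $a$ is confined. So $\nu_t(a_m,a_{m+n})$ is finite and constant on $V$. But
\eqref{deep} shows that its value at $x_j$ is at least $k_j$, a contradiction.
\end{proof}

\section{Proof of the finiteness theorem}\label{proof}

\subsection{Valuations.} Suppose for now that $(X,t,a)$ is defined over a number field $\K$. All
preperiodic parameters are then algebraic, and $\Sigma(a)$ is a Galois-stable subset of
$X(\overline\Q)$. For a place $v$ of $\K$, we define the \emph{shift locus}
$\mathcal S_v\subset\C_v$ by
\[
\mathcal S_v=
\begin{cases}
\C\setminus\M & \text{if $v$ is archimedean},\\[2pt]
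\{t:|d|_v\,|t|_v^{(d-1)/d}>1\} & \text{if $v$ is finite}.
\end{cases}
\]
We omit the index $v$ from absolute values.

\begin{lem}\label{val}
Let $v$ be finite. If $t\in\mathcal S_v$, then every preperiodic point $z$ of $f_t$ satisfies
\[
|z|=\rho:=|t|^{1/d}>1,\qquad|f_t'(z)|=\Lambda:=|d|\rho^{d-1}>1.
\]
If $t\notin\mathcal S_v$, then $f_t$ has no repelling cycle in $\C_v$.
\end{lem}

\begin{proof}
If $|t|\leq1$, every point with a bounded orbit has $|z|\leq1$, so $|f_t'(z)|\leq1$. Let $|t|>1$.
If $|z|>\rho$, then $|f_t(z)|=|z|^d$ and $z$ escapes. If $|z|<\rho$, then $|f_t(z)|=\rho^d>\rho$
and $z$ escapes as well. So bounded orbits lie on the circle $|z|=\rho$, where $|f_t'|=\Lambda$.
Finally, $\Lambda>1$ exactly when $t\in\mathcal S_v$.
\end{proof}

Let $v$ be any place, and let $t\in\mathcal S_v$. As in Lemma~\ref{motion}, the roots of
$f_t^n-f_t^m$ are simple. Hence each preperiodic point $z$ of $f_t$ has a unique analytic
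continuation $\gamma$ satisfying the same orbit relations. We call $S(t,z)=\gamma'(t)$ the
\emph{slope} at $(t,z)$. By the chain rule,
\begin{equation}\label{slope}
S(t,f_t(z))=1+f_t'(z)\,S(t,z).
\end{equation}
If $x$ is a tangency with $t(x)\in\mathcal S_v$, then in any local coordinate
\begin{equation}\label{tang}
a'(x)=S(t(x),a(x))\,t'(x).
\end{equation}

\subsection{The main goal.} We say that $a$ is \emph{exposed at $v$} if some preperiodic
parameter $x_1\in X(\C_v)$ satisfies $t(x_1)\in\mathcal S_v$. We want to show that one such
parameter, at one place, forces $\Sigma(a)$ to be finite. For this we compare the slopes at
nearby preperiodic points.

\subsection{Preliminary lemmas.}

\begin{lem}[\bf Variation of the slope]\label{lip}
Let $t_1\in\mathcal S_v$. There are constants $C,R>0$ such that, for all $t$ near $t_1$ and all
preperiodic points $z\neq w$ of $f_t$,
\[
|S(t,z)-S(t,w)|\leq C\,|z-w|\log\frac{R}{|z-w|}.
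\]
\end{lem}

\begin{proof}
Let $v$ be finite. The numbers $\rho$ and $\Lambda$ are constant near $t_1$. Fix $t$, and drop it
from the notation. By \eqref{slope}, $S(z)=(S(fz)-1)/f'(z)$. Applying this at a point of a finite
orbit where $|S|$ is largest, we find that $|S|\leq1/\Lambda<1$ at all preperiodic points.

Put $\rho_0=|d|\rho$ and $T(z,w)=|S(z)-S(w)|/|z-w|$. If $|z-w|\geq\rho_0$, then
$T(z,w)\leq1/(\Lambda\rho_0)$. Suppose that $0<|z-w|<\rho_0$. In the expansion of $f(w)-f(z)$ in
powers of $w-z$, the linear term has absolute value $\Lambda|z-w|$. The other terms have absolute
value at most $\rho^{d-2}|z-w|^2<\Lambda|z-w|$. Hence
\begin{equation}\label{expand}
|f(z)-f(w)|=\Lambda|z-w|.
\end{equation}
Moreover,
\[
S(z)-S(w)=\frac{S(fz)-S(fw)}{f'(z)}+\bigl(S(fw)-1\bigr)\Bigl(\frac1{f'(z)}-\frac1{f'(w)}\Bigr).
\]
Here $|S(fw)-1|=1$, and the last factor has absolute value at most
$|d|\rho^{d-2}|z-w|/\Lambda^2=|z-w|/(\Lambda\rho)$. It follows that
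\[
T(z,w)\leq\max\{T(fz,fw),\,1/(\Lambda\rho)\}.
\]
By \eqref{expand}, the two orbits reach distance at least $\rho_0$ after finitely many steps. So
$T\leq1/(\Lambda\rho_0)$ for all pairs. Since $|z-w|\leq\rho$, we may take $R=3\rho$.

Let $v$ be archimedean, and choose $\varepsilon$ such that the closed disk
$|t-t_1|\leq2\varepsilon$ avoids $\M$. Choose $R$ so that the filled Julia sets over this disk
lie in $\{|z|<R/2\}$. By Lemma~\ref{motion}, the continuations of $z$ and $w$ differ by a nowhere
vanishing holomorphic function $\delta$ on the open disk. Thus $\log(R/|\delta|)$ is positive and
harmonic there. Harnack's inequality gives
$|\delta'/\delta|\leq(2/\varepsilon)\log(R/|\delta|)$ for $|t-t_1|<\varepsilon$, as required.
\end{proof}

\begin{lem}[\bf Exposed marked points]\label{exposed}
If $a$ is exposed at some place, then $\Sigma(a)$ is finite.
\end{lem}

\begin{proof}
Let $x_1$ be a preperiodic parameter with $t(x_1)\in\mathcal S_v$, and let $s$ be a local
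coordinate centered at $x_1$. Let $\gamma$ be the continuation of $a(x_1)$. The function
$u=a-\gamma\circ t$ is not identically zero, because the $a_n$ are distinct. So it vanishes at
$x_1$ to a finite order $e\geq1$, and
\[
|u'/u|\sim|e|/|s|\qquad(s\to0).
\]
Suppose that $x\neq x_1$ is a tangency close to $x_1$. Then $a(x)$ and $\gamma(t(x))$ are
different preperiodic points of $f_{t(x)}$. By \eqref{tang},
\[
u'(x)=\bigl(S(t(x),a(x))-S(t(x),\gamma(t(x)))\bigr)\,t'(x).
\]
Lemma~\ref{lip} gives $|u'/u|=O(\log(1/|s|))$ at $x$, which is impossible for small $s$. Hence
some open disk $U\subset X_v^{\rm an}$ about $x_1$, on which $t$ is bounded, contains no tangency
other than possibly $x_1$.

We claim that $\mu_v(U)>0$. Otherwise $g_v$ is harmonic and nonnegative on $U$ and vanishes at
$x_1$, so it vanishes on $U$. The functions $a_j$ are then uniformly bounded on $U$. This
contradicts Lemma~\ref{rep}, since $x_1$ is repelling at $v$.

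Remove the Galois orbit of $x_1$ from $\Sigma(a)$. What remains is a Galois-stable set of
preperiodic parameters that does not meet $U$. By Theorem~\ref{equi}, it is finite.
\end{proof}

We now return to an arbitrary marked point over $\C$. Let $\Gamma=\{F=0\}$ be the Zariski closure
of the image of $(t,a):X\to\C^2$. We take $F$ irreducible, with one coefficient equal to $1$. The
last lemma is a form of the classical fact that a moving curve has finitely many envelopes.

\begin{lem}[\bf Transcendental curves]\label{transc}
If some coefficient of $F$ is transcendental, then $\Sigma(a)$ is finite.
\end{lem}

\begin{proof}
Choose a derivation $\partial$ of $\C$ that does not annihilate this coefficient. Let
$F^\partial$ be obtained by applying $\partial$ to the coefficients of $F$. It is nonzero, has
degree at most $\deg F$, and has a zero coefficient where $F$ has the coefficient $1$. So it is
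not divisible by $F$, and $\{F=F^\partial=0\}$ is finite.

Let $x$ be a tangency with $dt(x)\neq0$, and put $y=(t(x),a(x))$. There is a polynomial
$P=f_t^n(z)-f_t^m(z)\in\mathbb Z[t,z]$ such that $P(y)=0$ and $dP_y$ annihilates the nonzero
tangent vector $\xi=(t'(x),a'(x))$. Let $\partial y\in\C^2$ be obtained by applying $\partial$ to
the coordinates of $y$. From $P(y)=F(y)=0$ we get
\[
dP_y(\partial y)=0,\qquad F^\partial(y)+dF_y(\partial y)=0.
\]
If $dP_y\neq0$, then $\partial y$ is a multiple of $\xi$, so $dF_y(\partial y)=0$. If $dP_y=0$,
then $y$ is a singular point of $\{P=0\}$. By Lemma~\ref{motion}, $P$ is squarefree, so there are
finitely many singular points and they are algebraic. Hence $\partial y=0$. In both cases
$F^\partial(y)=0$, which leaves finitely many possibilities for $x$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{main}]
Suppose first that $a$ is critically related. There are infinitely many $x$ for which $0$ is
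periodic under $f_{t(x)}$. At such a point, $a_j(x)=a_{j+n}(x)=0$ for some $j\geq0$ and $n\geq1$.
Then
\[
a_{j+n+1}-a_{j+1}=a_{j+n}^d-a_j^d
\]
has a multiple zero at $x$. So $\Sigma(a)$ is infinite.

It remains to prove (i) and the other implication in (ii), and for both we may assume that
$\Sigma(a)$ is infinite. By Lemma~\ref{transc}, the curve $\Gamma$ is defined over a number field.
The map from $X$ to the normalization of $\Gamma$ has finite fibers and finitely many
ramification points. We may therefore assume that $X$ is this normalization. Then $(X,t,a)$ is
defined over a number field $\K$, and $t$ or $a$ has a pole at each puncture.

By Lemma~\ref{exposed}, $a$ is not exposed at any place of $\K$. At the finite places, together
with Lemma~\ref{val}, this says that the multiplier of every preperiodic parameter is an
algebraic integer. At the archimedean places, it says that the marked point obtained from each
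embedding $\K\to\C$ is confined.

Let $x$ be a tangency with $dt(x)\neq0$ and with multiplier $\lambda\neq0$. By
Theorem~\ref{conf}(ii), $\lambda$ is not a root of unity. By Kronecker's theorem, there is an
embedding $\iota:\overline\Q\to\C$ with $|\iota(\lambda)|>1$. Then $\iota(x)$ is a repelling
tangency of the marked point obtained from $\iota|_\K$. There are finitely many embeddings of
$\K$, and by Theorem~\ref{conf}(i) each of them gives finitely many repelling tangencies. Every
algebraic point has finitely many conjugates, so there are finitely many possibilities for $x$.
This proves (i).

Since $\Sigma(a)$ is infinite, it now contains infinitely many superattracting parameters. At
each of them both $a$ and $0$ are preperiodic. By Theorem~\ref{FG}, $a$ is critically related.
This proves (ii).
\end{proof}

\end{document}
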